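\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{dfntn}[thrm]{Definition}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\dz}{\partial_z}
\newcommand{\dx}{\partial_x}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}

\begin{document}

\title{Uniqueness and Non-Uniqueness of Weak Solutions of the Viscous Primitive Equations with Data of Low Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Weak solutions of the viscous primitive equations in dimension two are proven to be unique for all data of finite energy, with no-slip or stress-free conditions on a flat top and bottom. In the stress-free case measure-valued forces are admitted as well. In dimension three, with periodic and stress-free conditions, uniqueness is established for initial velocities in $L^4$ and forces in $L^1((0,T);L^4)$. It is shown to fail for some force in $L^1((0,T);L^p)$ whenever $p<3$.
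\end{abstract}

\section{Introduction}
\label{S1}

The subject of this work is the uniqueness of weak solutions of the primitive equations
\begin{equation}
\left\{\begin{array}{l}\displaystyle\frac{\partial v}{\partial t}-\Delta v+(v\cdot\nabla_x)v+w\,\dz v+\nabla_x\p=f\ \text{ in } Q=\Omega\times I,\\[1.2ex]
\dz\p=0,\ \ \div_x v+\dz w=0\ \text{ in } Q,\quad w=0\ \text{ for } z\in\{0,1\},\quad v(0)=v_0\ \text{ in }\Omega.\end{array}\right.
\label{E1.1}
\end{equation}
Here $I=(0,T)$ is a bounded interval, and $\Omega=G\times(0,1)$ has dimension $d\in\{2,3\}$ and points $(x,z)$. The horizontal velocity $v$ has $d-1$ components. We call $G\times\{0\}$ and $G\times\{1\}$ the lids, and we impose the following conditions throughout.
\begin{itemize}
\item If $d=2$, then $G$ is a circle, or a bounded interval with $v=0$ on the side walls. Each lid is either no-slip ($v=0$) or stress-free ($\dz v=0$).
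\item If $d=3$, then $G$ is a flat torus and both lids are stress-free.
\end{itemize}
The depth and the horizontal and vertical viscosities have been scaled to one. Temperature, rotation and topography are not considered.

Lions, Temam and Wang \cite{LTW} constructed global weak solutions for data of finite energy in 1992. To our knowledge it has remained open whether these solutions are unique, even for $d=2$; see \cite{LiTiti} and \cite{Ju2021}. The obstacle is that $w$ has one horizontal derivative less than $v$. For this reason the energy argument which settles the two-dimensional Navier-Stokes system does not close. We prove three results on this question.
\begin{itemize}
\item For $d=2$ weak solutions are always unique, and they depend H\"older continuously on the data (Theorem \ref{T2.1}).
\item For $d=3$ they are unique if $v_0\in L^4(\Omega)$ and $f\in L^1(I;L^4(\Omega))$ (Theorem \ref{T2.2}).
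\item For $d=3$ and every $p\in[2,3)$ there is a force in $L^1(I;L^p(\Omega))$ which produces two weak solutions starting from rest. Both satisfy the energy equality (Theorem \ref{T6.1}).
\end{itemize}
In dimension three we do not decide the range $3\le p<4$, nor the case of $f=0$ and general $v_0\in L^2(\Omega)$.

We briefly recall the closest earlier work. Strong solutions are global and unique by the theorem of Cao and Titi \cite{CaoTiti}. Uniqueness of weak solutions under the additional condition $\dz v_0\in L^2$ goes back to \cite{BGMR} for $d=2$; see \cite{Medjo}, \cite{Ju2017} for $d=3$, and \cite{Ju2021} for other kinds of partial regularity in $d=2$. Continuous initial data are treated in \cite{KPRZ}. Li and Titi \cite{LiTiti} admit small $L^\infty$ perturbations of data in $L^6$ with vertical derivative in $L^2$. In \cite{GGHHK} strong solutions are obtained for data close to horizontally continuous ones in $L^\infty_xL^1_z$, and conditional criteria are given in \cite{BinzIida}. The unconditional results in this list all ask for some differentiability or continuity of $v_0$, up to a small error. They do not cover arbitrary bounded data. Non-uniqueness is proven in \cite{BMT} for generalized solutions outside the energy class.

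Our method has some resemblance to that of the paper \cite{CK} of Casas and Kunisch on Navier-Stokes equations whose force is too rough for the energy method. They use a square root of the Stokes operator to carry the parabolic estimates to a space of negative order. They also split the velocity into a rough part and a part of finite energy, and estimate each in its own norm. The difference of two solutions of \eqref{E1.1} is driven by a force which is too rough in the variable $z$ only. We take the square root of the \emph{vertical} part of the hydrostatic Stokes operator. Writing it as an integral of resolvents, we can remove the worst term by an integration by parts, for all the boundary conditions above. A splitting into a small and a smooth part then leads to $L^4$ data, and the splitting of \cite{CK} to measure-valued forces. Measuring a difference with minus one half vertical derivative is an idea of Iftimie \cite{Iftimie} and Paicu \cite{Paicu} for the Navier-Stokes system without vertical viscosity. A logarithmic loss is absorbed in the manner of Yudovich \cite{Yudovich}.

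The paper is arranged as follows. Section \ref{S2} contains the uniqueness theorems and derives them from two propositions, which are proven in Sections \ref{S3} and \ref{S4}. Measure-valued forces are treated in Section \ref{S5}, and the counterexample is built in Section \ref{S6}. Two technical lemmas are proven in the Appendix.
\vspace{2mm}

\noindent\textbf{NOTATION}\vspace{2mm}

The norm and the scalar product of $L^2(\Omega)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We write $L^{r,s}=L^r(G;L^s(0,1))$, with norm $\|\cdot\|_{r,s}$. The Gagliardo-Nirenberg inequalities, applied to $g(x,\cdot)$ and to $x\mapsto\|g(x,\cdot)\|_{L^2(0,1)}$, give
\begin{align}
&\|g\|_{2,\infty}^2\le C\|g\|(\|g\|+\|\dz g\|),\qquad \|g\|_{4,2}^2\le C\|g\|\|g\|_{H^1},\label{E1.2}\\
&\|g\|_{\infty,2}^2\le C\|g\|(\|g\|+\|\dx g\|)\quad\text{if } d=2.\label{E1.3}
\end{align}
We set $\bar v=\int_0^1v\,dz$ and $w[v]=-\int_0^z\div_xv\,dz'$. Thus $\|w[v]\|_{2,\infty}\le\|\div_xv\|_{2,1}$. The space $H$ consists of all $v\in L^2(\Omega)^{d-1}$ with $\div_x\bar v=0$ if $G$ is a circle or a torus, and with $\bar v=0$ if $G$ is an interval. For $v\in H\cap W^{1,1}(\Omega)$ the function $w[v]$ vanishes on both lids. The orthogonal projection onto $H$ is $P$. By $V$ we denote the elements of $H\cap H^1(\Omega)$ which vanish on the side walls and on the no-slip lids. The energy class is
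\[
\mE=C_w([0,T];H)\cap L^2(I;V),
\]
where $C_w$ indicates weak continuity. Every $v\in\mE$ satisfies $v\in L^4(I;L^{4,2})$ and $w[v]\in L^2(I;L^{2,\infty})$.

\section{Well-Posedness Results}
\label{S2}

The convection term is represented by the trilinear form
\[
b(u,v,\phi)=-\int_\Omega\big[(u\cdot\nabla_x)\phi+w[u]\,\dz\phi\big]\cdot v.
\]

\begin{dfntn}
Let $v_0\in H$ and $f\in L^2(I;V')+L^1(I;L^2(\Omega))$. An element $v\in\mE$ is a weak solution of \eqref{E1.1} if $v(0)=v_0$ and
\begin{equation}
\frac{d}{dt}(v,\phi)+(\nabla v,\nabla\phi)+b(v,v,\phi)=\langle f,\phi\rangle\ \text{ in }\mathcal D'(I),\quad\forall\phi\in V\cap C^\infty(\bar\Omega).
\label{E2.1}
\end{equation}
\end{dfntn}

No energy inequality is required. The Galerkin method provides a weak solution whose norms in $L^\infty(I;H)$ and $L^2(I;V)$ are bounded in terms of the data; cf.\ \cite{LTW}. Our main result is the following.

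\begin{thrm}
Let $d=2$. For every $v_0\in H$ and $f\in L^2(I;V')$, system \eqref{E1.1} has exactly one weak solution. Moreover, for every $R>0$ there exist $C,\vartheta>0$ such that the solutions with data $\|v_{0i}\|+\|f_i\|_{L^2(I;V')}\le R$, $i=1,2$, satisfy
\begin{equation}
\|v_1-v_2\|_{L^4(I;H)}\le C\Big(\|v_{01}-v_{02}\|+\|f_1-f_2\|_{L^2(I;V')}\Big)^\vartheta.
\label{E2.2}
\end{equation}
\label{T2.1}
\end{thrm}

In dimension three a condition of integrability alone is sufficient.

\begin{thrm}
Let $d=3$. For every $v_0\in H\cap L^4(\Omega)$ and $f\in L^1(I;L^4(\Omega))$, system \eqref{E1.1} has exactly one weak solution.
\label{T2.2}
\end{thrm}

To prepare the proofs, let $A$ be the self-adjoint operator in $H$ associated with the form $(\dz y,\dz\phi)$ on
\[
D=\{y\in H:\dz y\in L^2(\Omega),\ y=0\text{ on the no-slip lids}\}.
\]
The square root $\Lambda=(1+A)^{1/2}$ has domain $D$, and $\|\Lambda y\|^2=\|y\|^2+\|\dz y\|^2$. If $G$ is an interval, then $A$ acts on the variable $z$ alone. Otherwise it commutes with horizontal translations. In both cases $\partial_{x_i}$ maps $V$ into $H$ and commutes on $V$ with bounded functions of $A$. Separation of variables yields an orthonormal basis of $H$ formed by joint eigenfunctions of $A$ and $-\Delta_x$. They belong to $C^\infty(\bar\Omega)$ and are also an orthogonal basis of $V$. We denote their span by $V_0$.

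\begin{lmm}
If $h$ is in the domain of $A$, then $Ah=-\dz^2h+c[h]$, where $c[h]$ does not depend on $z$, and
\[
\|\dz^2h\|+\|c[h]\|\le C\|\Lambda^2h\|,\qquad\|c[h]\|\le2\|\dz h\|_{2,\infty}.
\]
Further, $\dz h=0$ on the stress-free lids. If both lids are stress-free, then $c[h]=0$.
\label{L2.1}
\end{lmm}

In place of $\Lambda^{-1}$ we use the operator
\[
M=\int_0^1R_\tau\,d\tau,\qquad R_\tau=(1+\tau^2A)^{-1}.
\]
Since $\int_0^1(1+\tau^2\lambda^2)^{-1}d\tau=\lambda^{-1}\arctan\lambda$, we have $C^{-1}\le\Lambda M\le C$. For $y\in V$ we define
\[
\|y\|_-^2=(y,My),\qquad\|y\|_+^2=(y,My)+(\nabla y,\nabla My).
\]
These norms are equivalent to $\|\Lambda^{-1/2}y\|$ and $\|\Lambda^{-1/2}\nabla_xy\|+\|\Lambda^{1/2}y\|$, respectively. With Lemma \ref{L2.1} and \eqref{E1.2} it follows that
\begin{equation}
\|\dz My\|^2\le C\|y\|^2\le C'\|y\|_-\|y\|_+,\qquad\|\dz My\|_{H^1}+\|\nabla_xMy\|_{2,\infty}\le C\|y\|_{H^1}.
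\label{E2.3}
\end{equation}

If $v_1,v_2$ are weak solutions with forces $f_1,f_2$, then $y=v_1-v_2$ solves the linear equation
\begin{equation}
\frac{d}{dt}(y,\phi)+(\nabla y,\nabla\phi)+b(e,y,\phi)+b(y,e,\phi)=\langle g,\phi\rangle\quad\forall\phi\in V_0,
\label{E2.4}
\end{equation}
with $e=\frac12(v_1+v_2)$ and $g=f_1-f_2$. We are going to test it with $My$. To this end we put $N(e,y)=-b(e,y,My)-b(y,e,My)=N_1+N_2+N_3$, where
\[
N_1=\int_\Omega(e\otimes y+y\otimes e):\nabla_xMy,\quad N_2=\int_\Omega w[y]\,e\cdot\dz My,\quad N_3=\int_\Omega w[e]\,y\cdot\dz My.
\]

\begin{lmm}
Assume that $e\in L^4(I;L^{4,2})$, $w[e]\in L^2(I;L^{2,\infty})$, $g\in L^2(I;V')$, and that $y\in\mE$ satisfies \eqref{E2.4}. Then $\|y\|_-^2$ is absolutely continuous on $[0,T]$, and
\begin{equation}
\frac12\frac{d}{dt}\|y\|_-^2+\|y\|_+^2=\|y\|_-^2+N(e,y)+\langle g,My\rangle.
\label{E2.5}
\end{equation}
\label{L2.2}
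\end{lmm}

Both lemmas are proven in the Appendix. The theorems rest on the next two propositions.

\begin{prpstn}
Let $y\in V$.

(a) If $d=2$ and $e\in V$, then for every integer $J\ge1$, with $C$ independent of $J$,
\begin{equation}
|N(e,y)|\le C\sqrt J\,\|e\|_{H^1}\|y\|_-\big(\|y\|_++2^{-J/2}\|y\|_{H^1}\big)+C\|e\|_{\infty,2}\|y\|_-^{1/2}\|y\|_+^{3/2}.
\label{E2.6}
\end{equation}

(b) If both lids are stress-free and $e\in H\cap W^{1,3/2}(\Omega)$, then
\begin{align}
&|N(e,y)|\le C\|e\|_{\infty,4}\|y\|_-^{1/2}\|y\|_+^{3/2}&&\text{for } d\in\{2,3\},\label{E2.7}\\
&|N(e,y)|\le C_0\|e\|_{L^4}\|y\|_+^2&&\text{for } d=3.\label{E2.8}
\end{align}
\label{P2.1}
\end{prpstn}

\begin{prpstn}
Let $d=3$ and $f\in L^1(I;L^2(\Omega))$. Every weak solution satisfies the energy equality
\[
\frac12\|v(t)\|^2+\int_0^t\|\nabla v\|^2=\frac12\|v_0\|^2+\int_0^t(f,v)\quad\forall t\in[0,T].
\]
If $v_0\in L^4(\Omega)$ and $f\in L^1(I;L^4(\Omega))$, then $v:[0,T]\to L^4(\Omega)$ is bounded and continuous from the right.
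\label{P2.2}
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{T2.1}]
Let $v_1,v_2$ be any two weak solutions, define $y,e,g$ as above, and set $Y=\|y\|_-^2$. We insert \eqref{E2.6} in \eqref{E2.5} and use $\|My\|_{H^1}\le C\|y\|_+$. By Young's inequality,
\begin{equation}
Y'\le J\,k(t)\,Y+C2^{-J}\|y\|_{H^1}^2+C\|g\|_{V'}^2,\qquad k=C\big(1+\|e\|_{H^1}^2+\|e\|_{\infty,2}^4\big).
\label{E2.9}
\end{equation}
The function $k$ is integrable by \eqref{E1.3}, and it does not depend on $J$. Divide $[0,T]$ into finitely many intervals $[t_i,t_{i+1}]$ with $\int_{t_i}^{t_{i+1}}k\le\frac12\log2$. On each of them Gronwall's inequality gives
\begin{equation}
Y(t)\le C\,2^{J/2}\Big(Y(t_i)+\|g\|_{L^2(I;V')}^2+2^{-J}\|y\|_{L^2(I;V)}^2\Big)\quad\forall J\ge1.
\label{E2.10}
\end{equation}
If $g=0$ and $Y(t_i)=0$, we let $J\to\infty$ and obtain $Y=0$ on $[t_i,t_{i+1}]$. Uniqueness follows by induction on $i$.

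Consequently every weak solution is the Galerkin limit. Its energy norm, and the number of intervals above, are therefore bounded in terms of $R$. Minimizing \eqref{E2.10} over $J$ we find
\[
Y(t)\le C_R\big(Y(t_i)+\|g\|^2_{L^2(I;V')}\big)^{1/2}\quad\text{on } [t_i,t_{i+1}].
\]
We iterate this estimate and use $\|y\|^4\le CY\|y\|_{H^1}^2$, which follows from \eqref{E2.3}. This gives \eqref{E2.2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2.2}]
Let $v_1,v_2$ be weak solutions with the same data, and let $[0,t_0]$ be the maximal interval on which $y=0$. Suppose that $t_0<T$. By mollification we find $e_N\in H\cap C^\infty(\bar\Omega)$ with $\|e(t_0)-e_N\|_{L^4}\le1/(4C_0)$. We split $e(t)=e_N+e_S(t)$. Proposition \ref{P2.2} provides $t_1>t_0$ such that $\|e_S(t)\|_{L^4}\le1/(2C_0)$ on $[t_0,t_1]$. Applying \eqref{E2.8} to $e_S$ and \eqref{E2.7} to $e_N$ we get
\[
|N(e,y)|\le\tfrac12\|y\|_+^2+C\|y\|_-^{1/2}\|y\|_+^{3/2}\le\|y\|_+^2+C\|y\|_-^2\quad\text{a.e.\ in }(t_0,t_1).
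\]
By \eqref{E2.5} and Gronwall's inequality $y=0$ on $[t_0,t_1]$. This contradicts the choice of $t_0$.
\end{proof}

\section{Proof of Proposition \ref{P2.1}}
\label{S3}

For $e\in H\cap W^{1,3/2}(\Omega)$ we have $e\in L^3(\Omega)$ and $w[e]\in L^{3/2}(\Omega)$. By \eqref{E2.3} and $H^1(\Omega)\subset L^6(\Omega)$, the function $N(e,\cdot)$ is then continuous on $V$. Hence we may assume that $y\in V_0$. The proof has five steps.

{\em (i) Dyadic pieces.} For $j\ge0$ let $E_j$ be the spectral projection of $\Lambda$ for the interval $[2^j,2^{j+1})$. We set
\[
y_j=E_jy,\qquad\alpha_j=2^{-j/2}\|y_j\|,\qquad\beta_j=2^{-j/2}\|\nabla_xy_j\|.
\]
Then $\sum\alpha_j^2\le C\|y\|_-^2$, $\sum\beta_j^2\le C\|y\|_+^2$, and $\sum2^j\beta_j^2\le\|y\|_{H^1}^2$. Separating $j<J$ from $j\ge J$ we obtain
\begin{equation}
\sum_j\beta_j+\Big(\sum_j(j+1)\beta_j^2\Big)^{1/2}\le C\sqrt J\,\big(\|y\|_++2^{-J/2}\|y\|_{H^1}\big).
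\label{E3.1}
\end{equation}
Let $K=\dz\Lambda^{-2}$ and $Zh=\Lambda^{-2}h+c[\Lambda^{-2}h]$. Lemma \ref{L2.1} shows that these operators are bounded on $H$, that $Kh$ vanishes on the stress-free lids, and that
\begin{equation}
h=-\dz Kh+Zh\quad\forall h\in H.
\label{E3.2}
\end{equation}
In particular $Z$, like $K$ and $M$, commutes with $\nabla_x$. For $h\in E_jH$, Lemma \ref{L2.1} and \eqref{E1.2} give
\begin{equation}
2^j\big(\|Mh\|+\|Kh\|\big)+\|\dz Mh\|+\|\dz Kh\|+2^{j/2}\big(\|Kh\|_{2,\infty}+\|Zh\|\big)\le C\|h\|.
\label{E3.3}
\end{equation}
Integration of \eqref{E3.2} in $z$ yields
\begin{equation}
w[y]=\div_xKy+\omega,\qquad\omega=-(\div_xKy)|_{z=0}-\int_0^z\div_xZy\,dz'.
\label{E3.4}
\end{equation}
The function $\omega$ vanishes on the stress-free lids, because $w[y]$ and $Ky$ do. From \eqref{E3.3} we infer
\begin{equation}
\|\omega\|+\|\dz\omega\|\le C\sum_j\beta_j.
\label{E3.5}
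\end{equation}
If both lids are stress-free, then $\omega=-\int_0^z\div_x\Lambda^{-2}y\,dz'$, and we have the better bound $\|\omega\|_{2,\infty}\le C\|y\|_+$.

{\em (ii) Cancellation in $N_3$.} For $0<\tau<1$ put $\psi=R_\tau y$ and $c_\tau=\tau^2c[\psi]$. By Lemma \ref{L2.1} we have $y=\psi-\tau^2\dz^2\psi+c_\tau$ and $\|c_\tau\|\le C\tau^2\|\Lambda^2\psi\|\le C\|y\|$. Thus
\[
y\cdot\dz\psi=\dz\Big(\tfrac12|\psi|^2-\tfrac12|\tau\dz\psi|^2+c_\tau\cdot\psi\Big).
\]
Since $w[e]$ vanishes on both lids and $\dz w[e]=-\div_xe$, it follows that
\begin{equation}
N_3=\int_0^1\!\!\int_\Omega\div_xe\,\Big(\tfrac12|\psi|^2-\tfrac12|\tau\dz\psi|^2+c_\tau\cdot\psi\Big)\,d\tau.
\label{E3.6}
\end{equation}
The pair $\Psi_\tau=(\psi,\tau\dz\psi)$ satisfies $\|\Psi_\tau\|^2=(y,R_\tau y)$ and $\|\nabla_x\Psi_\tau\|^2=(\nabla_xy,R_\tau\nabla_xy)$. In addition,
\[
\|\dz\Psi_\tau\|^2\le C\big(\|\Lambda\psi\|^2+\tau^2\|\Lambda^2\psi\|^2\big)\le C(\Lambda y,R_\tau\Lambda y).
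\]
Integrating in $\tau$ we arrive at
\begin{equation}
\int_0^1\|\Psi_\tau\|^2d\tau=\|y\|_-^2,\qquad\int_0^1\|\Psi_\tau\|_{H^1}^2d\tau\le C\|y\|_+^2.
\label{E3.7}
\end{equation}

{\em (iii) A product estimate for $d=2$.} Let $e\in V$, $e_k=E_ke$ and $\gamma_k=\|e_k\|_{H^1}$, so that $\sum\gamma_k^2=\|e\|_{H^1}^2$. Consider finite sums $h=\sum h_n$ and $\eta=\sum\eta_j$ of smooth functions with
\[
2^{n/2}\|h_n\|+2^{-n/2}\|\dz h_n\|\le\sigma_n,\qquad2^{j/2}\|\eta_j\|+2^{-j/2}\|\dz\eta_j\|\le C\alpha_j.
\]
Assume that every product $e_kh_n\eta_j$ vanishes on both lids. We claim that
\begin{equation}
\Big|\int_\Omega e\,h\,\dz\eta\Big|\le C\|e\|_{H^1}\|y\|_-\Big[\sum_n\sigma_n+\Big(\sum_n(n+1)\sigma_n^2\Big)^{1/2}\Big].
\label{E3.8}
\end{equation}
Indeed, $\|e_k\|\le2^{-k}\gamma_k$ and $\|\dx\dz e_k\|\le2^{k+1}\gamma_k$. Therefore \eqref{E1.3} gives
\[
\|e_k\|_{\infty,2}\le C2^{-k/2}\gamma_k,\qquad\|\dz e_k\|_{\infty,2}\le C2^{k/2}\gamma_k.
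\]
Interpolating in $z$ for fixed $x$ we get $\|e_k\|_{L^\infty}\le C\gamma_k$. Also $\|h_n\|_{2,\infty}\le C\sigma_n$ by \eqref{E1.2}. Let $m=\max\{k,n\}$. H\"older's inequality with the pairs $(L^\infty,L^2)$ and $(L^{\infty,2},L^{2,\infty})$ shows that
\[
2^{m/2}\|e_kh_n\|+2^{-m/2}\|\dz(e_kh_n)\|\le C\gamma_k\sigma_n.
\]
We estimate directly if $j\le m$, and we integrate by parts in $z$ if $j>m$. In both cases
\[
\Big|\int_\Omega e_kh_n\,\dz\eta_j\Big|\le C\,2^{-|m-j|/2}\gamma_k\sigma_n\alpha_j.
\]
The sequence $\tilde\alpha_m=\sum_j2^{-|m-j|/2}\alpha_j$ has $\ell^2$ norm at most $C\|y\|_-$. Hence the left hand side of \eqref{E3.8} is bounded by a multiple of
\[
\sum_n\sigma_n\sum_{k>n}\gamma_k\tilde\alpha_k+\sum_n\sigma_n\tilde\alpha_n\sum_{k\le n}\gamma_k.
\]
Since $\sum_{k\le n}\gamma_k\le\sqrt{n+1}\,\|e\|_{H^1}$, the claim follows from Schwarz's inequality.

{\em (iv) Proof of (a).} For $N_2$ we use \eqref{E3.8} with $\eta_j=My_j$ and $h=w[y]$. According to \eqref{E3.4} we take $h_0=\dx Ky_0+\omega$, and $h_n=\dx Ky_n$ for $n\ge1$. By \eqref{E3.3} and \eqref{E3.5} the choices $\sigma_0=C\sum_j\beta_j$ and $\sigma_n=C\beta_n$, $n\ge1$, are admissible. The factors $e_k$ vanish on the no-slip lids, and the factors $h_n$ on the stress-free lids. With \eqref{E3.1} we see that $|N_2|$ is bounded by the first term on the right of \eqref{E2.6}.

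By \eqref{E3.2},
\[
N_1=-2\int_\Omega e\,(\dx My)\,\dz Ky+2\int_\Omega e\,(\dx My)\,Zy.
\]
The first integral is treated by \eqref{E3.8} with $h_n=\dx My_n$, $\sigma_n=C\beta_n$ and $\eta_j=Ky_j$. This time the $\eta_j$ vanish on the stress-free lids. Since $c[\Lambda^{-2}y]$ does not depend on $z$, we have $\|Zy\|_{2,\infty}\le C\|y\|$. So the second integral is at most $C\|e\|_{\infty,2}\|y\|_+\|y\|$. By \eqref{E2.3} this gives the last term of \eqref{E2.6}.

Finally we combine \eqref{E3.6} with Ladyzhenskaya's inequality $\|\Psi_\tau\|_{L^4}^2\le C\|\Psi_\tau\|\|\Psi_\tau\|_{H^1}$ and with \eqref{E1.3}, \eqref{E2.3}, \eqref{E3.7}. The result is
\[
|N_3|\le C\|\dx e\|\int_0^1\Big(\|\Psi_\tau\|_{L^4}^2+\|c_\tau\|\|\Psi_\tau\|_{\infty,2}\Big)d\tau\le C\|e\|_{H^1}\|y\|_-\|y\|_+.
\]

{\em (v) Proof of (b).} We have $\|h\|_{2,4}^2\le\|h\|\|h\|_{2,\infty}$ for any $h$. Hence \eqref{E1.2} and \eqref{E3.3} imply $\|\nabla_xMy_j\|_{2,4}+\|\nabla_xKy_j\|_{2,4}\le C2^{-j/4}\beta_j$. Summing over $j$ and using the better bound for $\omega$ we obtain
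\[
\|\nabla_xMy\|_{2,4}+\|w[y]\|_{2,4}\le C\|y\|_+.
\]
Consequently
\[
|N_1|+|N_2|\le C\|y\|_+\min\Big\{\|e\|_{\infty,4}\big(\|y\|+\|\dz My\|\big),\ \|e\|_{L^4}\big(\|y\|_{4,2}+\|\dz My\|_{4,2}\big)\Big\}.
\]
The first expression is estimated by \eqref{E2.3}. For the second one let $d=3$. We use the embedding $H^{1/2}(G;L^2(0,1))\subset L^{4,2}$, and then the inequality $\sqrt s\le s/\lambda+\lambda$ on the joint spectrum of $1-\Delta_x$ and $\Lambda$:
\[
\|y\|_{4,2}+\|\dz My\|_{4,2}\le C\|(1-\Delta_x)^{1/4}y\|\le C\|y\|_+.
\]
Thus $N_1$ and $N_2$ obey \eqref{E2.7} and \eqref{E2.8}. In \eqref{E3.6} we now have $c_\tau=0$, and $\Psi_\tau$ vanishes on the side walls. An integration by parts in $x$ gives
\[
|N_3|\le\int_0^1\|\nabla_x\Psi_\tau\|\min\big\{\|e\|_{\infty,2}\|\Psi_\tau\|_{2,\infty},\ \|e\|_{L^4}\|\Psi_\tau\|_{L^4}\big\}\,d\tau.
\]
The required bounds follow from \eqref{E1.2}, the embedding $H^1(\Omega)\subset L^4(\Omega)$, and \eqref{E3.7}. \qed

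\section{Proof of Proposition \ref{P2.2}}
\label{S4}

It is known from \cite{CaoTiti} and \cite{LiTiti} that the two-dimensional character of the pressure leads to $L^p$ estimates. We need such an estimate for an arbitrary weak solution, and we obtain it by renormalization in the sense of \cite{DL}. Since $P\phi=\phi-\nabla_x\Delta_x^{-1}\div_x\bar\phi$ is bounded on $L^2(\Omega)$ and $L^4(\Omega)$, we may assume that $f=Pf$.

{\em I - A chain rule.} Every scalar function $\zeta\in H^1(\Omega)$ satisfies
\begin{equation}
\int_\Omega\big(v\cdot\nabla_x\zeta+w[v]\,\dz\zeta\big)=0\quad\text{for a.a. } t.
\label{E4.1}
\end{equation}
We insert $P\phi$ in \eqref{E2.1}, with arbitrary $\phi\in C^\infty(\bar\Omega)^2$, and use \eqref{E4.1} for $\zeta=v\cdot\phi$. This shows that $v$ is a weak solution of the Neumann problem for
\begin{equation}
\partial_tv-\Delta v=f-\nabla_x\p-(v\cdot\nabla_x)v-w[v]\dz v,\qquad\p=-\Delta_x^{-1}\div_x\div_x\overline{v\otimes v}.
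\label{E4.2}
\end{equation}
The Calder\'on-Zygmund inequality gives $\|\nabla_x\p\|_{L^{4/3}(G)}\le C\|\nabla v\|\|v\|_{4,2}$. Hence the right hand side of \eqref{E4.2} belongs to $L^1(Q)$. As $\p$ does not depend on $z$, we also have
\begin{equation}
\int_Q|\nabla_x\p||v|\le C\int_0^T\|\nabla v\|\|v\|_{4,2}^2\,dt<\infty.
\label{E4.3}
\end{equation}
Let $\Phi\in C^2(\mathbb R^2)$ with $\Phi(0)=0$, $\Phi'(0)=0$ and $\Phi''$ bounded. We assert that for $0\le s<t\le T$
\begin{equation}
\int_\Omega\Phi(v(t))+\int_s^t\!\!\int_\Omega\sum_{i=1}^3\Phi''(v)\partial_iv\cdot\partial_iv=\int_\Omega\Phi(v(s))+\int_s^t\!\!\int_\Omega(f-\nabla_x\p)\cdot\Phi'(v).
\label{E4.4}
\end{equation}
Suppose first that $\Phi$ has compact support. We extend \eqref{E4.2} to a three-dimensional torus by even reflection in $z$, mollify in space, and apply the classical chain rule. Since $\Phi'$ and $\Phi''$ are bounded and continuous, the mollification can be removed. The convection term disappears by \eqref{E4.1} with $\zeta=\Phi(v)$.

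In the general case we apply this to $\Phi_R(\xi)=\Phi(\xi)\chi(|\xi|/R)$, with a smooth cut-off $\chi$. The bounds $|\Phi_R|\le C|\xi|^2$, $|\Phi_R'|\le C|\xi|$ and $|\Phi_R''|\le C$ are uniform in $R$. By \eqref{E4.3} and dominated convergence we can let $R\to\infty$, and \eqref{E4.4} follows. The choice $\Phi(\xi)=|\xi|^2/2$ gives the energy equality, because $\div_x\bar v=0$.

{\em II - Estimate of the pressure term.} For $k>0$ we take
\[
\mu(r)=\frac{r}{\sqrt{1+r^2/k^2}},\qquad\Phi_k(\xi)=\int_0^{|\xi|}\mu(r)^2r\,dr.
\]
Then $\min\{r,k\}/\sqrt2\le\mu(r)\le\min\{r,k\}$. With $\mu=\mu(|\xi|)$ we have
\[
\Phi_k'(\xi)=\mu^2\xi,\qquad\mu^2\le\Phi_k''(\xi)\le3\mu^2,\qquad\Phi_k(\xi)\ge\tfrac14\mu^2|\xi|^2.
\]
Set $F=|v|\mu(|v|)$, $\Theta=\|\mu(|v|)\nabla v\|$ and $n(x)=\|v(x,\cdot)\|_{L^2(0,1)}$. Observe that $\|\nabla F\|\le2\Theta$. As functions of $r^2$, $\mu(r)^2$ is concave and $r^2\mu(r)^2$ is convex. So Jensen's inequality yields
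\[
\|\mu(|v|)\|_{L^2(0,1)}\le\mu(n),\qquad\mu(n)^2\le n\mu(n)\le\|F\|_{L^2(0,1)}.
\]
We split $\p=\p_1+\p_2$ by restricting $\overline{v\otimes v}$ in \eqref{E4.2} to the sets $\{n\le k\}$ and $\{n>k\}$. Recall that $|\overline{v\otimes v}|\le n^2$. On the first set $n\le\sqrt2\mu(n)$, and on the second one $k\le\sqrt2\mu(n)$. With norms taken over $G$ we get
\begin{align*}
\|\p\,\mu(n)\|_{L^2}&\le\|\p_1\|_{L^{8/3}}\|\mu(n)\|_{L^8}+k\|\p_2\|_{L^2}\\
&\le C\|n\|_{L^4}\big(\|\mu(n)\|_{L^8}^2+\|n\mu(n)\|_{L^4}\big)\le C\|v\|_{4,2}\|F\|_{4,2}.
\end{align*}
An integration by parts in $x$, \eqref{E1.2} and Young's inequality now lead to
\begin{align*}
\Big|\int_\Omega\nabla_x\p\cdot\Phi_k'(v)\Big|&\le C\|\p\,\mu(n)\|_{L^2(G)}\Theta\le C\|v\|_{4,2}\|F\|^{1/2}(\|F\|+\Theta)^{1/2}\Theta\\
&\le\Theta^2+C\big(1+\|v\|_{4,2}^4\big)\|F\|^2.
\end{align*}

{\em III - Conclusion.} Since $|\Phi_k'(v)|^{4/3}\le F^2$, the force term is at most $\|f\|_{L^4}\|F\|^{3/2}$. Moreover $\|F\|^2\le4\int_\Omega\Phi_k(v)$. Thus \eqref{E4.4} and Gronwall's inequality give
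\[
1+\int_\Omega\Phi_k(v(t))\le\Big(1+\int_\Omega\Phi_k(v(s))\Big)\exp\Big\{C\int_s^t\big(1+\|v\|_{4,2}^4+\|f\|_{L^4}\big)\Big\},
\]
with $C$ independent of $k$. As $k\to\infty$, $\Phi_k(\xi)$ increases to $|\xi|^4/4$. The choice $s=0$ shows that $v$ is bounded in $L^4(\Omega)$, hence weakly continuous in this space. For general $s$ we obtain $\limsup_{t\downarrow s}\|v(t)\|_{L^4}\le\|v(s)\|_{L^4}$. Continuity from the right follows from the uniform convexity of $L^4(\Omega)$. \qed

\section{Measure-Valued Forces}
\label{S5}

In this section we prove the analogue for \eqref{E1.1} of the result in \cite{CK} on forces with values in the space $\mathcal M(\Omega)$ of finite measures. Let $d=2$ and let both lids be stress-free. Then $Pg=g-\bar g$ if $G$ is an interval; on a circle the mean value of $g$ is added. So $P$ is bounded on $\mathcal M(\Omega)$. It commutes with the heat semigroup $e^{t\Delta}$ for our boundary conditions. For a weakly$^*$ measurable $f\in L^q(I;\mathcal M(\Omega))$ and $\lambda\ge0$ we set
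\[
v_S^\lambda(t)=\int_0^te^{(t-s)(\Delta-\lambda)}Pf(s)\,ds.
\]
In particular, $v_S^0$ solves the hydrostatic Stokes problem with force $f$.

\begin{thrm}
If $q>4$, $f\in L^q(I;\mathcal M(\Omega))$ and $v_0\in H$, then exactly one $v\in v_S^0+\mE$ satisfies \eqref{E2.1} and $v(0)=v_0$.
\label{T5.1}
\end{thrm}

\begin{proof}
The kernel of $e^{t\Delta}$ is a product of one-dimensional heat kernels. For a measure $m$ of norm one and $t\le T$ it follows that
\[
\|e^{t\Delta}m\|_{\infty,2}+\|\dx e^{t\Delta}m\|_{2,1}\le Ct^{-3/4},\qquad\|e^{t\Delta}m\|_{\infty,4}+\|e^{t\Delta}m\|_{W^{1,3/2}}\le Ct^{-7/8}.
\]
Hence $v_S=v_S^\lambda$ belongs to $L^q(I;L^{\infty,4}\cap W^{1,3/2}(\Omega))$. Since $q'<4/3$, the norm of $t^{-3/4}e^{-\lambda t}$ in $L^{q'}(I)$ tends to zero as $\lambda\to\infty$. Given $\varepsilon>0$, we can thus fix $\lambda$ so that
\[
\|v_S(t)\|_{\infty,2}+\|w[v_S(t)]\|_{2,\infty}\le\varepsilon\quad\forall t\in I.
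\]
The difference $v_S^0-v_S$ solves the Stokes problem with force $\lambda v_S\in L^\infty(I;H)$, so it lies in $\mE$. We therefore look for $v=v_S+v_N$ with $v_N\in\mE$, $v_N(0)=v_0$, and
\[
\frac{d}{dt}(v_N,\phi)+(\nabla v_N,\nabla\phi)+b(v_S+v_N,v_S+v_N,\phi)=\lambda(v_S,\phi).
\]
For the Galerkin approximations in $V_0$ we have $b(v_S+v_N,v_N,v_N)=0$ and
\[
|b(v_S+v_N,v_S,v_N)|\le C\big(\|v_S\|_{\infty,4}^2+\varepsilon^2+\varepsilon\|v_N\|_{H^1}\big)\|\nabla v_N\|.
\]
For small $\varepsilon$ they are consequently bounded in $L^\infty(I;H)\cap L^2(I;V)$. Each of their Fourier coefficients is equicontinuous in time. So a subsequence converges strongly in $L^2(Q)$, while the vertical velocities converge weakly in $L^2(Q)$. The limit is a solution.

For two solutions we have $y\in\mE$ and $e=v_S+e_N$ with $e_N\in\mE$, and Lemma \ref{L2.2} applies. We estimate $N(e_N,y)$ by \eqref{E2.6} and $N(v_S,y)$ by \eqref{E2.7}. This gives \eqref{E2.9} with $g=0$ and the integrable function
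\[
k=C\big(1+\|e_N\|_{H^1}^2+\|e_N\|_{\infty,2}^4+\|v_S\|_{\infty,4}^4\big).
\]
Then \eqref{E2.10} implies $y=0$ as before.
\end{proof}

\section{Non-Uniqueness in Dimension Three}
\label{S6}

We finally show that Theorem \ref{T2.1} does not extend to $d=3$. For the Navier-Stokes system the corresponding fact is due to Albritton, Bru\'e and Colombo \cite{ABC}.

\begin{thrm}
Let $d=3$ and $2\le p<3$. There exists $f\in L^1(I;L^p(\Omega))\cap L^2(I;V')$ such that \eqref{E1.1} with $v_0=0$ has two different weak solutions. Both satisfy the energy equality.
\label{T6.1}
\end{thrm}

We use a device which goes back to Golovkin \cite{Golovkin}: if $y$ solves the equation linearized at $e$, then $e+y$ and $e-y$ solve the nonlinear equation with the same force. Near the origin our field $e$ is linear in $x$, a classical source of explicit perturbations; cf.\ \cite{CC}.

\begin{proof}
We choose $0<\gamma<\delta<\frac12$ so close to $\frac12$ that $\sigma(r)=\delta-1+(2\delta+\gamma)/r$ satisfies
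\begin{equation}
\sigma(p)>0,\qquad\sigma(6/5)>\tfrac12,\qquad2\delta+\gamma>1.
\label{E6.1}
\end{equation}
This is possible because the limiting value of $\sigma(r)$ is $\frac3{2r}-\frac12$. Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Fix $T_0\le\min\{1,T\}$ such that $2T_0^\gamma<1$ and the disc $|x|\le2T_0^\delta$ embeds in $G$. A function on $(0,T_0]$ is called flat if each of its spatial Sobolev norms is $O(t^n)$ for every $n$.

{\em (i) An explicit solution in the plane.} We set
\[
B_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad B_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad\mathcal R(t)=e^{4(\log t)B_2},\quad S(t)=-\frac4t\,\mathcal R(t)(B_1+B_2)\mathcal R(t)^{-1}.
\]
The matrix $\mathcal R(t)$ is a rotation, and $S(t)$ has trace zero. By differentiation,
\[
a(t)=t^4\mathcal R(t)\begin{pmatrix}1\\0\end{pmatrix}\ \text{ solves }a'=-Sa,\qquad X(t)=\mathcal R(t)e^{-4(\log t)(B_1+2B_2)}\ \text{ solves }X'=SX.
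\]
The eigenvalues of $B_1+2B_2$ are $\pm i\sqrt3$. Hence $X$ and $X^{-1}$ are bounded, and
\[
\Sigma(t)=2\int_0^tX(t)X(s)^{-1}\big(X(t)X(s)^{-1}\big)^{\top}ds
\]
satisfies $C^{-1}t\le\Sigma(t)\le Ct$. Let $\rho(\cdot,t)$ be the centered Gaussian density on $\mathbb R^2$ with covariance $\Sigma(t)$. Since $\Sigma'=S\Sigma+\Sigma S^\top+2$, it solves $\partial_t\rho+Sx\cdot\nabla_x\rho=\Delta_x\rho$. Thus $U_0=\rho\,a$ satisfies
\[
\partial_tU_0-\Delta_xU_0+(Sx\cdot\nabla_x)U_0+SU_0=0.
\]

{\em (ii) Localization in $x$.} Write $S(t)x=\nabla_x^\perp\varphi(x,t)$ with $\varphi$ a quadratic form in $x$, and put $u=\nabla_x^\perp[\chi(|x|/t^\delta)\varphi]$. This field is divergence free on $G$. It equals $Sx$ for $|x|\le t^\delta$, vanishes for $|x|\ge2t^\delta$, and obeys
\begin{equation}
|\nabla_x^mu|\le C_mt^{-1+(1-m)\delta},\qquad|\partial_tu|\le Ct^{\delta-2}.
\label{E6.2}
\end{equation}
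Let $\mL U=\partial_tU-\Delta_xU+(u\cdot\nabla_x)U+(U\cdot\nabla_x)u$ and $U_1=\chi(2|x|/t^\delta)U_0$. The residual $\mL U_1$ is supported in $t^\delta/2\le|x|\le t^\delta$. It is flat because $\delta<\frac12$.

We solve $\mL U_2=-\mL U_1$ on $G\times(\varepsilon,T_0)$ with $U_2(\varepsilon)=0$. By \eqref{E6.2} and $\div_xu=0$, the energy estimates on $G$ read
\[
\frac{d}{dt}\|\nabla_x^mU_2\|\le\frac{C_m}t\|\nabla_x^mU_2\|+C_mt^{-1-m}\|U_2\|_{H^{m-1}}+\|\nabla_x^m\mL U_1\|,
\]
where the middle term is absent for $m=0$. The Gronwall factor $(t/s)^{C_m}$ is only a power. So induction on $m$ shows that $U_2$ is flat, uniformly in $\varepsilon$. Letting $\varepsilon\to0$ along a subsequence we obtain a flat solution $U_2$ on $(0,T_0]$. Then $U=U_1+U_2$ satisfies
\[
\mL U=0,\qquad\|U(t)\|_{C^m(G)}\le C_mt^{3-m/2},\qquad|U(0,t)|\ge C^{-1}t^3\ \text{ for small }t.
\]

{\em (iii) Localization in $z$.} The function $\Gamma(z,t)=t^{-1/2}\sum_{n\in\mathbb Z}\exp(-(z-2n)^2/4t)$ solves the heat equation. It is even and $2$-periodic in $z$. We define
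\[
e=u(x,t)\,\chi(z/t^\gamma),\qquad y_1=U(x,t)\,\dz^2\Gamma(z,t).
\]
Both fields take values in $V$, with $w[e]=0$, $\bar y_1=0$ and $w[y_1]=-(\div_xU)\,\dz\Gamma$. Moreover $\|y_1(t)\|_{C^1}\le Ct$, and $y_1$ is not flat. For the linearized operator
\[
\mK y=\partial_ty-\Delta y+(e\cdot\nabla_x)y+(y\cdot\nabla_x)e+w[y]\,\dz e
\]
we compute
\[
\mK y_1=\big(\chi(z/t^\gamma)-1\big)\big[(u\cdot\nabla_x)U+(U\cdot\nabla_x)u\big]\dz^2\Gamma-(\div_xU)\,\dz\Gamma\,\dz e.
\]
This vanishes for $z\le t^\gamma$. By the Gaussian decay of $\Gamma$ there is $c>0$ such that
\begin{equation}
\|\mK y_1(t)\|_{H^m}\le C_m\exp(-c\,t^{2\gamma-1})\quad\forall m\ge0.
\label{E6.3}
\end{equation}

{\em (iv) A correction of finite energy.} Let $y_2$, with values in $V$, solve the linear problem $P\mK y_2=-P\mK y_1$ on $(\varepsilon,T_0)$ with stress-free lids and $y_2(\varepsilon)=0$. From $|w[y_2]|\le z^{1/2}\|\div_xy_2\|_{L^2(0,1)}$ and $\|z^{1/2}\dz e\|_{\infty,2}\le Ct^{\delta-1}$ we infer
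\[
\Big|\int_\Omega w[y_2]\,\dz e\cdot y_2\Big|\le Ct^{\delta-1}\|\nabla y_2\|\|y_2\|.
\]
Since $|\nabla_xe|\le Ct^{-1}\le Ct^{2\delta-2}$, the energy estimate becomes
\[
\frac{d}{dt}\|y_2\|^2+\|\nabla y_2\|^2\le Ct^{2\delta-2}\|y_2\|^2+\|\mK y_1\|^2.
\]
With \eqref{E6.3} it follows that
\[
\|y_2(t)\|^2+\int_\varepsilon^t\|\nabla y_2\|^2\le C\int_0^t\exp\big(Cs^{2\delta-1}-2c\,s^{2\gamma-1}\big)\,ds.
\]
Because $\gamma<\delta<\frac12$, the right hand side is $O(t^n)$ for every $n$. We now reflect evenly in $z$ and apply the $H^m$ estimates for the heat equation on a torus. All derivatives of $e$ are bounded by powers of $1/t$, and $\|w[y_2]\|_{H^m}\le C\|y_2\|_{H^{m+1}}$. Therefore, for some exponents $n_m$,
\[
\|y_2(t)\|_{H^{m+1}}^2+\int_\varepsilon^t\|y_2\|_{H^{m+2}}^2\le C_m\int_\varepsilon^t\Big(s^{-n_m}\|y_2\|_{H^{m+1}}^2+\|\mK y_1\|_{H^m}^2\Big)ds.
\]
By induction $y_2$ is flat, uniformly in $\varepsilon$, and we may again let $\varepsilon\to0$. The sum $y=y_1+y_2$ satisfies $P\mK y=0$ on $(0,T_0]$ and $\|y(t)\|_{C^1}\le Ct$. It is not zero, since $y_1$ is not flat.

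{\em (v) The two solutions.} The fields $v_\pm=e\pm y$ both satisfy \eqref{E2.1} on $(0,T_0)$ with
\[
f=\big[\partial_te-\Delta e+(e\cdot\nabla_x)e\big]+\big[(y\cdot\nabla_x)y+w[y]\,\dz y\big].
\]
The second bracket is bounded. By \eqref{E6.2} and $\gamma<\delta<\frac12$ the first one is $O(t^{\delta-2})$, while $|e|\le Ct^{\delta-1}$ and $|\nabla e|\le Ct^{-1}$. The support of $e(t)$ has measure at most $Ct^{2\delta+\gamma}$. Hence
\[
\|e(t)\|_{L^p}\le Ct^{\sigma(p)},\qquad\|\nabla e(t)\|^2\le Ct^{2\delta+\gamma-2},\qquad\|f(t)\|_{L^r}\le C\big(1+t^{\sigma(r)-1}\big).
\]
In view of \eqref{E6.1}, the fields $v_\pm$ belong to the energy class on $(0,T_0)$, and $v_\pm(t)\to0$ in $H$ as $t\to0$. Likewise $f\in L^1((0,T_0);L^p(\Omega))\cap L^2((0,T_0);L^{6/5}(\Omega))$, and $L^{6/5}(\Omega)$ maps continuously into $V'$. For $t>T_0$ we set $f=0$ and continue $v_\pm$ as weak solutions. The energy equality holds by Proposition \ref{P2.2}.
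\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{L2.1}]
For $\zeta\in C_0^\infty(\Omega)^{d-1}$ we have $\dz\zeta\in D$. Hence $(Ah,\dz\zeta)=(\dz h,\dz^2\zeta)$, which means that the distribution $c=Ah+\dz^2h$ does not depend on $z$. Taking $\chi\in C_0^\infty(0,1)$ with integral one we find
\[
c=\int_0^1(\chi\,Ah-\chi'\,\dz h)\,dz.
\]
This proves the first estimate. An integration by parts now gives
\[
(c,\phi)=\int_G\big[\dz h\cdot\phi\big]_{z=0}^{z=1}\,dx\quad\forall\phi\in D.
\]
The left hand side vanishes if $\bar\phi=0$, and such functions have arbitrary traces on the stress-free lids. So $\dz h=0$ on these lids. Then the right hand side vanishes for all $\phi\in D$, and $c$ is orthogonal to $H$ by density. Consequently
\[
\|c\|^2=(c,Ah+\dz^2h)=\int_Gc\cdot\big[\dz h\big]_{z=0}^{z=1}\,dx,
\]
which yields the remaining assertions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L2.2}]
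Let $\Pi_n$ be the projection onto the first $n$ joint eigenfunctions. It commutes with $M$ and is orthogonal in both $H$ and $V$. By \eqref{E2.4} the function $y^n=\Pi_ny$ is absolutely continuous, and for every $t\in[0,T]$
\[
\tfrac12\|y^n(t)\|_-^2-\tfrac12\|y^n(0)\|_-^2=\int_0^t\Big(\|y^n\|_-^2-\|y^n\|_+^2-b(e,y,My^n)-b(y,e,My^n)+\langle g,My^n\rangle\Big).
\]
For $\zeta\in V$, H\"older's inequality, \eqref{E1.2} and \eqref{E2.3} give
\begin{align*}
|b(e,y,M\zeta)|+|b(y,e,M\zeta)|&\le C\|e\|_{4,2}\|y\|_{4,2}\|\zeta\|_{H^1}\\
&\quad+C\big(\|w[e]\|_{2,\infty}\|y\|_{4,2}+\|w[y]\|_{2,\infty}\|e\|_{4,2}\big)\|\zeta\|^{1/2}\|\zeta\|_{H^1}^{1/2}.
\end{align*}
For $\zeta=y^n$ the right hand side is at most its value for $\zeta=y$, which is integrable over $I$. We have $y^n(t)\to y(t)$ in $H$ for all $t$, and in $V$ for almost all $t$. Dominated convergence gives the integrated form of \eqref{E2.5}.
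\end{proof}

\end{document}
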